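\documentclass[a4paper,10pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{miniremark}[theorem]{}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\HM}{\mathcal H}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\bP}{\mathbf P}
\newcommand{\bT}{\mathbf T}
\newcommand{\tm}{\tilde\mu}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fd}{\mathfrak d}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sing}{Sing}

\title{The singular set of an anisotropic stationary integral varifold\\ in $\R^3$ has dimension less than two}
\author{Claude}
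\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\phi$ be a smooth uniformly convex norm on $\R^3$. We prove that the singular set of every $\phi$-stationary integral $2$-varifold has Hausdorff dimension at most $2-\eps_0$, where $\eps_0>0$ depends only on $\phi$. Nothing is assumed about multiplicity, area ratios, orientability or stability. In every dimension $n$, we prove that an integral $n$-varifold in $\R^{n+1}$ with bounded anisotropic mean curvature has a unique tangent plane, approached at a power rate, outside a set of dimension at most $n-\eps_0$.
\end{abstract}

\section{Introduction}

Let $\phi$ be a uniformly convex norm on $\R^{n+1}$, smooth away from the origin. An integral $n$-varifold $V$ in an open set $U\subseteq\R^{n+1}$, with weight measure $\mu$ and unit normal $\nu$, has anisotropic area $\int\phi(\nu)\ud\mu$ and first variation
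$$\delta_\phi V(X)=\int\bigl(\phi(\nu)\dv X-\nu\cdot DX\,\nabla\phi(\nu)\bigr)\ud\mu .$$
We say that $V$ is \emph{$\phi$-stationary} if $\delta_\phi V=0$, and that it has \emph{bounded mean $\phi$-curvature} if $\|\delta_\phi V\|\le C\mu$. A point of $\spt\mu$ is \emph{regular} if near it $V$ is an integer multiple of a smooth embedded hypersurface. The other points of $\spt\mu$ form the set $\Sing V$.

Such varifolds are the natural limits of critical and almost critical hypersurfaces. They underlie the recent bubbling theorem of Santilli \cite{San}, who identifies the weakness of their structure theory as a main difficulty of the subject. His argument uses regularity at points of multiplicity one. Limits of hypersurfaces may have any multiplicity, and this leads to the following question.
\begin{equation}\tag{SP}\label{SP}
\mbox{\it How large can the singular set of a $\phi$-stationary integral varifold be?}
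\end{equation}

For the Euclidean norm the answer has two parts. The monotonicity formula makes all blow-ups cones, so the points without a planar tangent cone form a set of dimension at most $n-1$. At points with a planar tangent cone, Allard's theorem \cite{All72} applies only if the multiplicity is one. Higher multiplicity remained open for fifty years, even for surfaces in $\R^3$; cf.\ \cite{BDD}, and \cite{BDF,HS25} for partial results. The recent preprints \cite{OA1,OA2} prove that in the Euclidean case the singular set is $\HM^n$-null, and indeed has dimension at most $n-1$.

For a general norm neither part is available, since the monotonicity formula holds only for ellipsoidal norms \cite{All74}. Allard \cite{All86} proved a multiplicity one regularity theorem under a lower density bound. Kolasi\'nski and Santilli \cite{KS25,KS26} obtained quadratic flatness, regularity near almost every point of density one, and locality of the mean $\phi$-curvature. The lower density bound now follows from the Michael--Simon inequality of Firester and Tsiamis \cite{FT}, which extends work of De Philippis and Pigati \cite{DPP}; see \cite{DFT} for higher codimension. To our knowledge the literature gives no bound on the size of $\Sing V$ in the presence of multiplicity, and no dimension bound below $n$ for the set of points without a tangent plane.

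Our main result addresses \eqref{SP} in three-dimensional space.

\begin{theorem}[cf.\ Section \ref{sec main}]\label{thm main}
For every smooth uniformly convex norm $\phi$ on $\R^3$ there exists $\eps_0>0$ such that every $\phi$-stationary integral $2$-varifold $V$ in an open subset of $\R^3$ satisfies
$$\dim_{\HM}\Sing V\le2-\eps_0 .$$
\end{theorem}

We call $z\in\spt\mu$ a \emph{H\"older flat point} if there are a hyperplane $\Pi$ and $\alpha>0$ such that the rescalings of $\mu$ about $z$ converge to a finite positive multiple of $\HM^n|_\Pi$, and
$$\dist(x-z,\Pi)=O(|x-z|^{1+\alpha})\quad\text{as $x\to z$ in }\spt\mu .$$
Theorem \ref{thm main} is the combination of two results. The first replaces the stratification by tangent cones. It holds in every dimension, and covers the boundaries considered in \cite{San}.

\begin{theorem}[cf.\ Section \ref{sec tangent}]\label{thm flat}
There exists $\eps_0=\eps_0(n,\phi)>0$ such that, for every integral $n$-varifold in $U\subseteq\R^{n+1}$ with bounded mean $\phi$-curvature, the points of $\spt\mu$ that are not H\"older flat form a set of Hausdorff dimension at most $n-\eps_0$.
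\end{theorem}

\begin{theorem}[cf.\ Section \ref{sec main}]\label{thm branch}
If $n=2$ and $V$ is a $\phi$-stationary integral varifold, then the singular H\"older flat points form a set of Hausdorff dimension zero.
\end{theorem}

Two crossing planes show that $\eps_0\le1$ in Theorem \ref{thm main}. We do not determine the best $\eps_0$, and we do not know whether Theorem \ref{thm main} extends to $n\ge3$; cf.\ Remark \ref{rmk dimension}.

Theorem \ref{thm flat} follows from a gain of integrability for the mollified stress tensor of $V$. For symmetric tensors such a gain is Serre's compensated integrability \cite{Ser}, but the anisotropic stress is not symmetric. We prove instead a non-concentration estimate of the kind established by Gennaioli and Rindler \cite{GR} and used in \cite{FT}, by a subharmonicity computation in the manner of Stein and Weiss. The point is that the estimate is uniform over arbitrarily thin boxes. It can therefore be iterated with affine renormalization, in the spirit of \cite{DFS} and of the induction on scales in \cite{Guth}.

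For Theorem \ref{thm branch} we follow Almgren's plan of studying the frequency of $V$ relative to its average sheet. As in \cite{BDF,OA1}, the average is approximated by successively corrected solutions. The obstacle is that small necks may carry a definite part of the energy. In \cite{OA1} this is overcome by a signed comparison of mass and tilt, which uses the special form of the Euclidean stress. Here a two-point identity, modelled on interaction Morawetz estimates, confines all but a negligible part of the nonlinear behaviour to discs of small total radius. We then use variations that are constant on these discs, so that the stress inside the necks never appears.

\section{Preliminaries}

\subsection*{Basic background}

We write $\bB_r(z)$ for open balls in $\R^{n+1}$, $B_r(y)$ for open balls in $\R^n$, and $\bC_r=B_r(0)\times\R$. The constants $c,C>0$ may change from line to line. All constants are uniform when $\phi$ ranges in a compact family of smooth uniformly convex norms.

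\begin{miniremark}
For a unit vector $\nu$ put
$$\xi(\nu)=\nabla\phi(\nu),\qquad P(\nu)=I-\nu\otimes\nu,\qquad T(\nu)=\phi(\nu)I-\nu\otimes\xi(\nu).$$
Then $\delta_\phi V(X)=\int T(\nu):DX\ud\mu$ and $k\cdot P(\nu)k=|\nu\wedge k|^2$. For unit vectors $k,\nu$ we have $\phi(\nu)-|\xi(k)\cdot\nu|\asymp|\nu\wedge k|^2$, because $\phi$ is even and uniformly convex. Since $\xi(k)\cdot T(\nu)k=\phi(\nu)\phi(k)-(\xi(k)\cdot\nu)(\xi(\nu)\cdot k)$, while $T(\nu)\nu=0$ and $T(\nu)^{\mathsf T}\xi(\nu)=0$, it follows that
\begin{equation}\label{eq algebra}
\xi(k)\cdot T(\nu)k\asymp|\nu\wedge k|^2,\qquad|T(\nu)k|+|T(\nu)^{\mathsf T}\xi(k)|\le C|\nu\wedge k| .
\end{equation}
\end{miniremark}

We use the following consequences of the anisotropic Michael--Simon inequality.

\begin{theorem}[{cf.\ \cite[Theorem 1.2, Corollaries 1.5 and 1.6]{FT}, \cite[Section 2]{DPP}}]\label{thm MS}
Let $V$ be an integral $n$-varifold in $U\subseteq\R^{n+1}$ with $\|\delta_\phi V\|\le\Lambda\mu$.
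\begin{enumerate}
\item[(a)] $\mu(\bB_r(z))\ge cr^n$ whenever $z\in\spt\mu$, $\bB_r(z)\subseteq U$ and $\Lambda r\le c$.
\item[(b)] If $n=2$ and $\Lambda=0$, then $(\int f^2\ud\mu)^{1/2}\le C\int|P(\nu)\nabla f|\ud\mu$ for $f\in C^1_c(U)$.
\end{enumerate}
\end{theorem}

\subsection*{Two constancy lemmas}

Write points as $(y,t)\in\R^n\times\R$, and let $\nu'$ be the $\R^n$-component of $\nu$.

\begin{lemma}\label{lem layer}
Let $0<\eps<\ell$, $z_0=(y_0,t_0)$ with $y_0\in B_{8\ell}$, and $\Omega=B_{9\ell}\times(t_0-\ell,t_0+\ell)$. Suppose that $\mu(\bB_{\eps/2}(z_0))\ge c_0\eps^n$ and
$$\Bigl|\int\dv_yY\ud\mu\Bigr|\le C_0\int\bigl(|DY||\nu'|+|Y|\bigr)\ud\mu\quad\text{for }Y\in C^1_c(\Omega,\R^n).$$
If $\int_\Omega(|\nu'|+\eps)\ud\mu\le c\,\eps^{n+1}/\ell$ with $c=c(n,c_0,C_0)$ small, then
$$\mu\bigl(B_\eps(y)\times(t_0-\eps,t_0+\eps)\bigr)\ge c_0\eps^n/2\quad\text{for every }y\in B_{8\ell}.$$
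\end{lemma}

\begin{proof}
Take $\chi\in C_c^\infty(\bB_1,[0,1])$ equal to $1$ on $\bB_{1/2}$, and put $b(y)=\int\chi((z-(y,t_0))/\eps)\ud\mu(z)$. Then $b(y_0)\ge c_0\eps^n$ and $|\nabla b|\le C\eps^{-1}\int_\Omega(|\nu'|+\eps)\ud\mu$ on $B_{8\ell}$.
\end{proof}

The next lemma is a quantitative form of Allard's strong constancy lemma \cite{All86}; see also \cite[Section 2]{OA1}. Fix a radial mollifier $k$ on $\R^2$, positive exactly on $B_1$, and let $k_s=s^{-2}k(\cdot/s)$.

\begin{lemma}\label{lem CZ}
Suppose $b,\mathsf R,\mathsf g$ are finite measures with $\nabla b=\dv\mathsf R+\mathsf g$ in the $s$-neighbourhood of an open set $\Omega\subseteq\R^2$. Let $\Delta$ be the mass of $|\mathsf R|+s|\mathsf g|$, and let $b_{ac}$ be the density of the absolutely continuous part of $b$. Then:
\begin{enumerate}
\item[(a)] $|\nabla(b*k_s)|+|\partial_s(b*k_s)|\le Cs^{-3}\Delta$ in $\Omega$;
\item[(b)] $|\Omega\cap\{|b_{ac}-b*k_s|>\lambda\}|\le C\Delta/\lambda$ for $\lambda>0$;
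\item[(c)] $|\int\zeta\ud(b-b*k_s)|\le C\Delta(\|\zeta\|_\infty+s\|\nabla\zeta\|_\infty)$ for $\zeta\in C^1_c(\Omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate, since $\partial_sk_s=-\dv(yk_s/s)$. The field $\mathsf K(y)=\frac{y}{2\pi|y|^2}(1-\int_{B_{|y|}}k_s)$ vanishes outside $B_s$ and has divergence $\delta_0-k_s$. Hence $b-b*k_s=D\mathsf K*\mathsf R+\mathsf K*\mathsf g$. Here $\|\mathsf K\|_{L^1}\le Cs$, and convolution with $D\mathsf K$ is a Calder\'on--Zygmund operator, uniformly in $s$. Its weak $(1,1)$ bound, applied to mollifications, gives (b). Moving the convolutions onto $\zeta$ gives (c).
\end{proof}

\section{Tangent planes outside a lower-dimensional set}\label{sec tangent}

In this section $D=n+1$.

\begin{miniremark}\label{boxes}
Let $\mathcal G$ be the set of positive definite matrices $\int P(\nu)\ud\lambda(\nu)$, where $\lambda$ is a probability measure on the unit sphere. Let $G\in\mathcal G$ have least eigenvalue $h^2$, with unit eigenvector $\mathsf n$. Its other eigenvalues lie in $[\frac12,1]$. Define two Euclidean norms by
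$$|k|_G^2=k\cdot Gk,\qquad\|b\|_G^2=\Bigl|b-\frac{b\cdot\mathsf n}{\phi(\mathsf n)}\,\xi(\mathsf n)\Bigr|^2+h^2(b\cdot\mathsf n)^2 .$$
The map $\xi$ is odd and Lipschitz on the sphere, and $\tr(G^{-1}P(\nu))\asymp1+|\nu\wedge\mathsf n|^2/h^2$. Together with \eqref{eq algebra} this gives, with $C$ independent of $G$,
\begin{equation}\label{eq norms}
\bigl\||k|\xi(k)\bigr\|_G\le C|k|_G,\qquad|b\cdot T(\nu)k|\le C\|b\|_G|k|_G\tr(G^{-1}P(\nu)).
\end{equation}

A \emph{box} is a set $K=x_0+rG^{1/2}[-1,1]^D$, given together with $G\in\mathcal G$, such that $r\le h$. We write $3K$ for its concentric triple. A pair of smooth matrix fields $(\bT,\bP)$ on $3K$ is \emph{admissible} if $\bP$ is positive definite, $|\dv\bT|\le\tr\bP$, and
$$\bT(x)=\int T(\nu)\ud\lambda_x(\nu),\qquad\bP(x)=\int P(\nu)\ud\lambda_x(\nu)$$
for some nonnegative measures $\lambda_x$. For such a pair we put
$$m(K)=(\det G)^{1/D}\int_{3K}\tr(G^{-1}\bP),\qquad w(K)=\Bigl(\det\int_{3K}\bP\Bigr)^{1/D}\le m(K).$$
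\end{miniremark}

\begin{lemma}\label{lem nonconc}
For every $\eta>0$ there is $M=M(\eta,n,\phi)$ with the following property. Let $(\bT,\bP)$ be admissible on $3K$, let $\Lambda\ge3$ be an integer, and divide $K$ into $\Lambda^D$ translates $K_i$ of $K/\Lambda$. Then
$$\sum\bigl\{w(K_i):m(K_i)>M\Lambda^{-D}m(K)\bigr\}\le\eta\,m(K).$$
\end{lemma}

\begin{proof}
Change variables so that $K=[-1,1]^D$. Replace $\bP$ by $G^{-1/2}\bP G^{-1/2}$ and $\bT$ by $L\bT G^{-1/2}$, where $\|L^{\mathsf T}b\|_G=|b|$ for all $b$. Note that $|L|\le C/h\le C/r$. By \eqref{eq algebra} and \eqref{eq norms}, the new fields satisfy
\begin{equation}\label{eq normalized}
|\bT|+|\dv\bT|\le C\tr\bP,\qquad b(k)\cdot\bT k\ge c\,k\cdot\bP k\quad\text{for all }k,
\end{equation}
where $b(k)$ is independent of the point and $|b(k)|\le C|k|$. We normalize $\int_{3K}\tr\bP=1$.

Let $\chi$ be a cut-off function supported in $3K$ and equal to $1$ on $2K$. Let $\rho,\bP_t,\bT_t$ be the solutions of the heat equation with initial data $\mathbf 1_{3K}\tr\bP$, $\chi\bP$, $\chi\bT$, and put $\Theta=\bT_t/\rho$. Then $|\Theta|\le C_0$, $|\dv\bT_t|\le C\rho$, and the second inequality in \eqref{eq normalized} holds for $(\bT_t,\bP_t)$.

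Fix $\delta>0$. By concavity, $U_1=(\det\bP_t)^{1/D}-\delta\rho$ is supercaloric. Where $U_1>0$ we have $\bP_t\ge\delta^D\rho I$, hence $|\Theta^{-1}|\le C_\delta$. There the identity $\Theta\nabla\log\rho=\rho^{-1}\dv\bT_t-\dv\Theta$ gives $|\nabla\log\rho|\le C_\delta(1+|\nabla\Theta|)$. Put $\Psi=1+C_0^2-|\Theta|^2\ge1$. Then $(\partial_t-\Delta)(\rho\Psi)=2\rho|\nabla\Theta|^2$, so for $0<b<1$
$$(\partial_t-\Delta)(\rho^{1+b}\Psi)\ge\rho^{1+b}\bigl(2|\nabla\Theta|^2-bC_\delta(1+|\nabla\Theta|^2)\bigr)\quad\text{on }\{U_1>0\}.$$
For $b=b(\delta)$ small, the positive function $U_2=e^t\rho^{1+b}\Psi$ is therefore supercaloric on $\{U_1>0\}$.

It follows that $U=\min\{U_1,N^{-b}U_2\}$ is supercaloric everywhere, for each $N>0$. So $\int U(\cdot,t)$ is nondecreasing in $t$, and it is at most $CN^{-b}$ at $t=1$. Moreover $U\ge-\delta\rho$, and $U=U_1$ on $\{\rho\ge N\}$. Thus
$$\int_{\{\rho(\cdot,t)\ge N\}}(\det\bP_t)^{1/D}\le\delta+CN^{-b}\quad\text{for }0<t\le1 .$$
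At $t=\Lambda^{-2}$ we have $\bP_t\ge c\Lambda^D\int_{3K_i}\bP$ and $\rho\ge c\Lambda^Dm(K_i)$ on $K_i$. We conclude by taking $N=cM$, first with $\delta$ small and then with $M$ large.
\end{proof}

\begin{lemma}\label{lem integrability}
There is $a=a(n,\phi)\in(0,1)$ such that, if $(\bT,\bP)$ is admissible on $3K$, $\bP\ge I/2$ and $|\nabla\bP|\le L$ with $L\ge1$, then
$$\int_K(\det\bP)^{(1+a)/D}\le CL^{a/(2D+2)}\,|K|^{-a}m(K)^{1+a}.$$
\end{lemma}

\begin{proof}
Let $a\le1/D$ and $\mathcal F(K)=|K|^{-a}m(K)^{1+a}$. Divide $K$ as in Lemma \ref{lem nonconc}, and put
$$P_i=\int_{3K_i}\bP,\quad P_i^*=P_i+\Lambda^{-2}\tr(G^{-1}P_i)\,G,\quad m_i=m(K_i),\quad w_i=(\det P_i^*)^{1/D}.$$
Then $w_i\le w(K_i)+C\Lambda^{-2/D}m_i\le Cm_i$. For a small dimensional constant $c_1$, define $G_i\in\mathcal G$ and $r_i>0$ by
$$r_i^2G_i=c_1r^2\Lambda^{-2}P_i^*/\tr(G^{-1}P_i^*).$$
We have $cc_1r^2\Lambda^{-4}G\le r_i^2G_i\le c_1r^2\Lambda^{-2}G$. For $c_1$ small, $r_iG_i^{1/2}[-1,1]^D$ is therefore a box, and it is contained in a translate of $\frac12K_i$.

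Tile space by translates of this box, and keep the tiles $K'$ that meet $K_i$. They satisfy
$$3K'\subseteq3K_i,\qquad|K'|\ge c(w_i/m_i)^{D/2}|K_i|,\qquad\sum m(K')\le3^D(\det G_i)^{1/D}\tr(G_i^{-1}P_i^*)=3^DD\,w_i .$$
Hence $\sum\mathcal F(K')\le C(m_i/|K_i|)^a(m_iw_i)^{1/2}$. We sum over $i$, using $m_i\le m(K)$, $\sum m_i\le3^Dm(K)$, Lemma \ref{lem nonconc} and the Cauchy--Schwarz inequality. If $\Lambda^{-2/D}\le\eta$, the result is
$$\sum\mathcal F(K')\le C_1\bigl(M^a+\Lambda^{Da}\eta^{1/2}\bigr)\mathcal F(K),$$
where $C_1\ge1$ depends only on $n$.

Now choose $\eta$ with $3C_1\le\eta^{-1/(2D(2D+2))}$. Define $a$ by $\Lambda^{Da}=\eta^{-1/2}$, and take $\Lambda$ so large that $a\le1/D$, $M^a\le2$ and $\Lambda^{-2/D}\le\eta$. We have then covered $K$ by boxes whose diameters are at least $\Lambda$ times smaller, and the sum of $\mathcal F$ has grown by a factor at most $3C_1\le\Lambda^{a/(2D+2)}$.

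Repeat this $J$ times, where $\Lambda^J\asymp L$ and all final diameters are below $c/L$. On the triple of a final box $K'$ the values of $\bP$ are mutually comparable, so $\int_{K'}(\det\bP)^{(1+a)/D}\le C\mathcal F(K')$. Summing proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm flat}]
After rescaling, $\|\delta_\phi V\|\le\mu$. Fix a small cube $K$ with $4K\subseteq U$. Mollify $T(\nu)\mu$ and $P(\nu)\mu$ at scale $2\eps$, and add to them the averages of $T$ and $P$ over the sphere. This gives an admissible pair with $\bP\ge I/2$ and $|\nabla\bP|\le C\eps^{-D-1}$. In this proof $C$ may depend on $V$ and $K$. Put
$$E(z,r)=\min_{|k|=1}\int_{\bB_r(z)}|\nu\wedge k|^2\ud\mu .$$
Then $\bP\ge c\eps^{-D}E(z,\eps/2)I$ on $\bB_{\eps/2}(z)$. Lemma \ref{lem integrability} yields
$$\sum_z\eps^D\bigl(\eps^{-D}E(z,\eps/2)\bigr)^{1+a}\le C\eps^{-a/2},$$
where $z$ runs over a maximal $\eps/4$-separated subset of $K$. Let $\alpha=a/16$ and $\eps_0=a/4$. At most $C\eps^{-n+\eps_0}$ of these points have $E(z,\eps/2)>\eps^{n+2\alpha}$. Take $\eps=2^{-j}$. The points that lie in the corresponding balls for infinitely many $j$ form a set of dimension at most $n-\eps_0$. At every other point $z\in K\cap\spt\mu$ we have $E(z,r)=O(r^{n+2\alpha})$. We show that such a point, say $z=0$, is H\"older flat.

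By Theorem \ref{thm MS}(a), the minimizing directions at radii $r$ and $r/2$ differ, up to sign, by $O(r^\alpha)$. They converge to a unit vector, which we may take to be $e_D$, and
$$\int_{\bB_r}|\nu'|\ud\mu\le Cr^\alpha\mu(\bB_r).$$
Let $N(x)^2=|x-x_D\xi(e_D)/\phi(e_D)|^2+x_D^2$, so that $\xi(e_D)\cdot\nabla N=\phi(e_D)x_D/N$. Let $f$ be smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$, with $f'<0$ in between. Put $\Theta(r)=r^{-n}\int\phi(\nu)f(N/r)\ud\mu$. The test field $f(N/r)x$ gives
$$r\Theta'(r)=\phi(e_D)\,r^{-n-1}\int|f'(N/r)|\frac{x_D^2}{N}\ud\mu+O\bigl(r^\alpha\Theta(Cr)\bigr).$$
Integrating downwards from a small radius shows that $\Theta$ is bounded. Consequently $\Theta$ has a limit at $0$, and the first term on the right is integrable against $\mathrm dr/r$. Every blow-up of $\mu$ is therefore supported in $\{x_D=0\}$.

Since $T(\nu)=T(e_D)+O(|\nu'|)$, the first variation inequality in Lemma \ref{lem layer} holds. It shows that every blow-up is invariant under horizontal translations. So the rescalings of $\mu$ converge to one multiple of $\HM^n|_{\{x_D=0\}}$. By Theorem \ref{thm MS}(a) this multiple is positive, and $x_D=o(|x|)$ on $\spt\mu$.

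Finally, let $x\in\spt\mu$ with $\ell=|x|$ small. Lemma \ref{lem layer} applies with $\eps=\ell^{1+\alpha/(2D)}$, and gives a point of $\spt\mu$ within $2\eps$ of $x_De_D$. This is compatible with the preceding estimate only if $|x_D|\le C\eps$.
\end{proof}

\section{Stationary varifolds near a smooth solution}

From now on $n=2$. Put $F(p)=\phi(-p,1)$. A \emph{solution} is a smooth function $u$ with $\dv DF(\nabla u)=0$. Points of $\R^3$ are written $(x,x_3)$.

\begin{miniremark}\label{standing}
Throughout this section $V$ is a $\phi$-stationary integral varifold in $\bC_1$ with bounded support, $0\in\spt\mu$, and $u$ is a solution on $B_1$. We assume
$$\mu(\bC_1)\le M,\qquad|\nabla u|\le1,\qquad|D^iu|\le\kappa\le1\quad(2\le i\le5),\qquad\int_{\bC_1}(x_3-u)^2\ud\mu\le h^2 .$$
We fix a margin $0<d\le\frac1{100}$. Constants depend on $\phi$ and $M$, but not on $d,h,\kappa$. The notation $X\lesssim Y$ means $|X|\le d^{-C}Y$. We always assume $0<h\le d^{C}$ with $C$ large, so that each positive power of $h$ that occurs absorbs the factors $d^{-C}$. All estimates are interior. Each holds over a disc that is smaller than the previous one by a fixed fraction of $d$, and all hold over $B_{1-d}$. By interior regularity, each fixed derivative of $\nabla u$ is $\lesssim1$.
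\end{miniremark}

\begin{miniremark}\label{coordinates}
Put $t=x_3-u(x)$. Theorem \ref{thm MS}(a) gives $t\lesssim h^{1/2}$ on $\spt\mu$. The field $\xi_u=\nabla\phi(-\nabla u,1)$ is divergence free, and $\xi_u\cdot\nabla t=F(\nabla u)$. Let $\Psi(y,t)$ be the flow of $\xi_u/F(\nabla u)$ starting at $(y,u(y))$. We use $z=(y,t)$ as coordinates, and write $\pi(z)=y$. Note that $|x-y|\le C|t|$.

In these coordinates $V$ is an integral varifold. We denote its weight by $\tm$ and its normal by $\nu=(\nu',\nu_3)$, with $\nu_3\ge0$. It is stationary for the integrand
$$m(y)\psi(z,\nu)=\phi\bigl(\operatorname{cof}D\Psi(z)\,\nu\bigr),\qquad m(y)=F(\nabla u(y)).$$
Since $\dv\xi_u=0$, the product $F(\nabla u(x))\det D\Psi$ does not depend on $t$, and so equals $m(y)$. Hence
$$\psi(z,e_3)=1,\qquad\nabla_\nu\psi(z,e_3)=e_3 .$$
At $t=0$, with $b=-DF(\nabla u)/F(\nabla u)$, one computes
$$m\,\psi(z,(-p,1))=(1+p\cdot b)\,F\Bigl(\nabla u+\frac p{1+p\cdot b}\Bigr)=m+\tfrac12Ap\cdot p+O(|p|^3),\qquad A(y)=D^2F(\nabla u(y)).$$
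In this section we write $\xi=(\xi',\xi_3)=\nabla_\nu\psi(z,\nu)$, $a=A/m$, and
$$e=|\nu'|^2,\qquad\sigma=\nu'\cdot\xi',\qquad S=\psi I-\nu'\otimes\xi',\qquad\Theta_y(p)=\tfrac12(a(y)p\cdot p)I-p\otimes a(y)p .$$
By \eqref{eq algebra} and Taylor expansion, $\sigma\asymp e$, $|\partial_z\psi|\le C\kappa e$, and
\begin{equation}\label{eq taylor}
\psi,\xi_3=1+O(e),\qquad\xi'=a\nu'+O(e+|t||\nu'|),\qquad S=\nu_3I+\Theta_y(\nu')+O(|\nu'|^3+|t|e).
\end{equation}
Testing stationarity with $(Y/m,0)$ and with $\zeta e_3$ gives
\begin{align}
\Bigl|\int\bigl(S:D_yY-\xi_3\,\nu'\cdot\partial_tY\bigr)\ud\tm\Bigr|&\le C\kappa\int|Y|e\ud\tm,\label{H}\\
\Bigl|\int m\bigl(\sigma\,\partial_t\zeta-\nu_3\,\xi'\cdot\nabla_y\zeta\bigr)\ud\tm\Bigr|&\le C\kappa\int|\zeta|e\ud\tm .\label{V}
\end{align}
Finally put $\rho=\pi_\#\tm$, $\fe=\pi_\#(e\tm)$ and $N=\pi_\#(\nu_3\tm)$. By the area formula, $N$ is an integer valued function.
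\end{miniremark}

\begin{lemma}\label{lem basic}
We have $\int e\ud\tm\lesssim h^2$ and $\int t^4\ud\tm\lesssim h^4$. There is an integer $1\le Q\le C$ such that
$$|\rho*k_s-Q|+|N*k_s-Q|\lesssim h^2/s^2\quad(0<s\le cd),\qquad\int\zeta\ud\rho-Q\int\zeta\ud y\lesssim h^2\|\zeta\|_{C^1}.$$
\end{lemma}

\begin{proof}
Let $\chi$ be a cut-off function. The first bound follows from \eqref{V} with $\zeta=t\chi^2$. The second follows from Theorem \ref{thm MS}(b) with $f=\chi^2t^2$.

By \eqref{H}, both $\rho$ and $N$ satisfy the hypothesis of Lemma \ref{lem CZ} with $\Delta\lesssim h^2$, and $|\rho-N|\le\fe$. At scale $s=cd$, part (a) of that lemma shows that $N*k_s$ is constant up to an error $\lesssim h^2$. Part (b) shows that the constant can be taken to be an integer $Q$. The mass bound and Theorem \ref{thm MS}(a) give $1\le Q\le C$. The remaining claims follow from (c), and from (a) integrated in $s$.
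\end{proof}

We now fix two scales, one on each side of $h$:
$$\ell=h^{0.99},\qquad\eps=h^{1.01}.$$
By Lemma \ref{lem basic}, discs of radius $\ell$ have $\rho$-measure at most $C\ell^2$. The next lemma says that nearby sheets at almost the same height are almost parallel.

\begin{lemma}\label{lem twopoint}
For each fixed $C_0$,
$$\ell^{-2}\iint_{\{|y-\bar y|<16\ell,\ |t-\bar t|<C_0\eps\}}|\nu'-\bar\nu'|^2\ud\tm(z)\ud\tm(\bar z)\lesssim\eps h ,$$
where a bar denotes evaluation at $\bar z$.
\end{lemma}

\begin{proof}
Put $J=\nu_3\xi'$ and $w=1+\Lambda e$. We claim that for a large constant $\Lambda$,
\begin{equation}\label{eq pointwise}
\bar w\sigma+w\bar\sigma-\bar\xi_3\,\bar\nu'\cdot J-\xi_3\,\nu'\cdot\bar J\ge c|\nu'-\bar\nu'|^2-C|z-\bar z|^2(e+\bar e).
\end{equation}
Assume $\bar e\le e$, and let $c_1$ be small. If $|\bar\nu'|\le c_1|\nu'|$, the term $\sigma\ge ce$ dominates. Otherwise the terms containing $\Lambda$ contribute at least $c\Lambda c_1^2e^2$, and the remaining terms equal
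$$(\nu'-\bar\nu')\cdot(\xi'-\bar\xi')+O(e^2).$$
If $e\ge c_1$, a large $\Lambda$ proves the claim. If $e<c_1$, we also use that $\nu'\mapsto\xi'(z,\nu)$ is strongly monotone near $0$, and that $|\xi'(z,\bar\nu)-\bar\xi'|\le C|z-\bar z||\bar\nu'|$. This proves \eqref{eq pointwise}.

Let $\Gamma=\chi(y)\chi(\bar y)k_{32\ell}(y-\bar y)$, with $\chi$ a cut-off function. Let $\Xi=\Xi(t-\bar t)$ be odd and nondecreasing, with $|\Xi|\le C$, $\Xi'\ge1/\eps$ on $[-C_0\eps,C_0\eps]$, and $\Xi'=0$ outside twice that interval.

Apply \eqref{V} in the variable $z$ with $\zeta=\Gamma\Xi/m$, and integrate against $\bar w\ud\tm(\bar z)$. Since $\int|\nu'|\ud\tm\lesssim h$, we get
$$\iint\Gamma\Xi'\bar w\sigma-\iint\bar w\,\Xi\,J\cdot\nabla_y\Gamma\lesssim h .$$
Apply \eqref{H} in the variable $\bar z$ with $Y=\Gamma\Xi J(z)$, and integrate in $z$. We have $\bar S=\bar wI+O(\bar e)$ and $\nabla_{\bar y}\Gamma+\nabla_y\Gamma\lesssim k_{32\ell}$. Therefore
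$$\iint\Gamma\Xi'\bar\xi_3\,\bar\nu'\cdot J-\iint\bar w\,\Xi\,J\cdot\nabla_y\Gamma\lesssim h+\ell^{-3}\iint_{\{|y-\bar y|<32\ell\}}|\nu'|\bar e\lesssim h+\ell^{-3}\cdot\ell h\cdot h^2\lesssim h .$$
Subtract the two estimates, symmetrize in $(z,\bar z)$, and use \eqref{eq pointwise}. Its last term contributes $\lesssim\eps^{-1}\ell^2h^2\le h$.
\end{proof}

The following construction is related to the width functions of \cite{ACP}.

\begin{lemma}\label{lem collapse}
Let $O\subseteq\R^2$ be a finite union of open discs whose radii have sum $s_0$. There are a finite union $O'\supseteq O$ of open discs whose radii have sum at most $42s_0$, and a $3$-Lipschitz map $\Phi:\R^2\to\R^2$, such that $\Phi$ is locally constant on $O$, $\Phi(y)=y$ outside $O'$, and $|\Phi(y)-y|\le3s_0$ everywhere.
\end{lemma}

\begin{proof}
Let the discs be $B_{s_i}(y_i)$. Let $\delta(y,y')$ be the infimum, over paths from $y$ to $y'$, of the length outside $O$. Projecting a path onto the distance from $y$ gives, with $s=|y-y'|$,
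$$\delta(y,y')\ge s-2\sum\{s_i:B_{s_i}(y_i)\cap B_s(y)\ne\varnothing\}.$$
Define $\Phi_j(y)=\inf_{y'}(y'\cdot e_j+2\delta(y,y'))$ for $j=1,2$. Each $\Phi_j$ is $2$-Lipschitz, locally constant on $O$, and between $y\cdot e_j-2s_0$ and $y\cdot e_j$.

If $\Phi(y)\neq y$, the sum above exceeds $s/4$ for some $s>0$. Then either $y\in B_{2s_i}(y_i)$ for some $i$, or $\sum\{s_i:y_i\in B_{2s}(y)\}>s/4$. By Vitali's lemma, the points of the second kind are covered by finitely many discs of total radius at most $40s_0$.
\end{proof}

The next theorem is the key estimate. It gives the inner variation formula of the Dirichlet energy outside a small set, with an error that is an arbitrarily small fraction of the energy inside that set.

\begin{theorem}\label{thm inner}
For each $\eta\in(0,\frac12)$ there is $\gamma>0$ such that the following holds if $h\le d^{C(\eta)}$. There is a function $\theta=\theta(y)\in[0,1]$ with
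\begin{equation}\label{eq negligible}
\int\bigl((1-\theta)|\nu'|^3+\theta|t||\nu'|\bigr)\ud\tm\lesssim h^{2+\gamma}
\end{equation}
such that, for all $X\in C^2_c(B_{1-d},\R^2)$ and with $C$ independent of $\eta$,
\begin{equation}\label{eq inner}
\Bigl|\int(1-\theta)\,\Theta_y(\nu'):DX\ud\tm\Bigr|\le C\int\bigl(\kappa|X|+\eta\,\theta|DX|\bigr)e\ud\tm+d^{-C}h^{2+\gamma}\|X\|_{C^2}.
\end{equation}
\end{theorem}

\begin{proof}
Call a point $y_0\in\ell\mathbf Z^2$ \emph{good} if $E(y_0):=\fe(B_{9\ell}(y_0))\le h^{0.13}\ell^2$, and \emph{bad} otherwise. The number of bad points is $\lesssim h^{-0.11}$.

\emph{Good points.} Let $y_0$ be good. Over $B_{9\ell}(y_0)$ we have $\int|\nu'|\ud\tm\le Ch^{0.065}\ell^2$, while $\eps^3/\ell=h^{0.06}\ell^2$. So Lemma \ref{lem layer} applies at every point $(y,t_0)$ of $\spt\tm$ over $B_{8\ell}(y_0)$. The slab $B_{8\ell}(y_0)\times(t_0-\eps,t_0+\eps)$ thus has mass at least $c\ell^2$. The total mass over this disc is at most $C\ell^2$. Hence the union of these slabs has at most $C$ components, each of thickness at most $C\eps$.

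Let $\tm_i$ be the restrictions of $\tm$ to the components. Each has mass comparable to $\ell^2$ and satisfies \eqref{H} over $B_{8\ell}(y_0)$. Let $p_i$ be the $\tm_i$-average of $\nu'$, so that $|p_i|^2\le CE(y_0)/\ell^2$. Put
$$E'(y_0)=\sum_i\int|\nu'-p_i|^2\ud\tm_i\le E(y_0),\qquad\Delta(y_0)=\sqrt{E(y_0)E'(y_0)}+h^{0.01}E(y_0).$$
Lemma \ref{lem twopoint} gives $\sum E'(y_0)\lesssim\eps h$, and therefore $\sum\Delta(y_0)\lesssim h^{2.005}$, both sums being over the good points.

From $|\nu'|^3\le|\nu'||\nu'-p_i|+|p_i|e$ and \eqref{eq taylor} we obtain
\begin{equation}\label{eq cubic}
\int\Bigl(|\nu'|^3+\bigl|S-\nu_3\bigl(I+\Theta_{y_0}(p_i)\bigr)\bigr|\Bigr)\ud\tm_i\le C\Delta(y_0).
\end{equation}
The constant matrix $I+\Theta_{y_0}(p_i)$ is close to $I$. By \eqref{H}, the integer valued function $N_i=\pi_\#(\nu_3\tm_i)$ therefore satisfies the hypothesis of Lemma \ref{lem CZ} with $s=\ell$ and $\Delta\le C\Delta(y_0)$. By parts (a) and (b), on $B_\ell(y_0)$ the function $N_i*k_\ell$ is within $C\Delta(y_0)/\ell^2$ of one integer. This error is small, so Lemma \ref{lem basic} shows that these integers add up to $Q$. Define
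$$\mathbf S=\pi_\#(S\tm)*k_\ell-QI,\qquad\mathbf\Theta=\pi_\#(\Theta_y(\nu')\tm)*k_\ell,\qquad\fe_\ell=\fe*k_\ell .$$
Then $|\mathbf\Theta|\le C\fe_\ell$, and we have proved that
\begin{equation}\label{eq good}
\int_{B_\ell(y_0)}|\mathbf S-\mathbf\Theta|\ud y\le C\Delta(y_0)\quad\text{for every good }y_0 .
\end{equation}

\emph{Bad points.} Let $O_0$ be the union of the discs $B_{3\ell}(y_0)$ over the bad points. Its total radius is $\lesssim h^{0.88}$. Apply Lemma \ref{lem collapse} repeatedly, to get sets $O_{i+1}=O_i'$ and maps $\Phi_i$ for $0\le i\le J$. Here $J$ is the largest integer with $42^{J+1}\le h^{-0.1}$. All these sets have total radius at most $h^{3/4}$.

The field $X_i=X\circ\Phi_i$ satisfies $DX_i=0$ on $O_i$ and $DX_i=DX$ almost everywhere outside $O_{i+1}$. Moreover $|DX_i|\le C|DX|+Ch^{3/4}\|X\|_{C^2}$. By \eqref{H} with $Y=X_i*k_\ell$, and because $\int\dv X_i=0$,
$$\Bigl|\int\mathbf S:DX_i\ud y\Bigr|\le C\kappa\int|X_i|\fe_\ell\ud y .$$
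Only the complement of $O_0$ contributes on the left, so \eqref{eq good} gives
$$\Bigl|\int_{\R^2\setminus O_i}\mathbf\Theta:DX\Bigr|\le C\kappa\int|X|\fe_\ell+C\int_{O_{i+1}\setminus O_i}|DX|\fe_\ell+d^{-C}h^{2.005}\|X\|_{C^2}.$$

Average these inequalities with the weights $\lambda_i=\eta(1-\eta)^i$ for $i<J$ and $\lambda_J=(1-\eta)^J$. Put $\theta_0=\sum_i\lambda_i\mathbf 1_{O_i}$. For $i<J$ we have $\theta_0=(1-\eta)^{i+1}$ on $O_{i+1}\setminus O_i$, so $\lambda_i\le2\eta\theta_0$ there. The last weight satisfies $\lambda_J\le h^{c\eta}$. Hence
$$\Bigl|\int(1-\theta_0)\mathbf\Theta:DX\Bigr|\le C\int(\kappa|X|+\eta\theta_0|DX|)\fe_\ell+d^{-C}h^{2+\gamma}\|X\|_{C^2}.$$
Moving the mollifier gives \eqref{eq inner} for $\theta=\theta_0*k_\ell$, at a cost $\lesssim\ell h^2\|X\|_{C^2}$.

Finally, $\theta=1$ on $B_\ell(y_0)$ for bad $y_0$, and $\int\theta\ud\tm\le C|O_J|\le Ch^{3/2}$. With \eqref{eq cubic} and $t\lesssim h^{1/2}$ this gives \eqref{eq negligible}.
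\end{proof}

Let $\mathbf p(x,x_3)=x$. Define the \emph{mean height} $\bar u$ by $\mathbf p_\#(x_3\mu)=\bar u\,\mathbf p_\#\mu$. For a function $u$ and $r>0$ put
$$H_u(r)=\int_{\bC_r}(r^2-|x|^2)^3(x_3-u)^2\ud\mu,\qquad W(r)=H_{\bar u}(r).$$
The function $W$ depends only on $V$, and
\begin{equation}\label{eq variance}
H_u(r)=W(r)+\int_{\bC_r}(r^2-|x|^2)^3(\bar u-u)^2\ud\mu .
\end{equation}

\begin{lemma}\label{lem centre}
There is a solution $u'$ on $B_{1-d}$ with $\|u'-u\|_{C^5}\lesssim h$ and $\int_{\bC_{1-d}}(\bar u-u')^2\ud\mu\lesssim h^{2+1/32}$.
\end{lemma}

\begin{proof}
Let $L=\dv(A\nabla\,\cdot)$ and $b=\pi_\#(t\tm)$. Use \eqref{V} with $\zeta=\zeta(y)$ and \eqref{H} with $Y=tA\nabla\zeta$. They give $\int L\zeta\ud b\lesssim h^2\|\zeta\|_{C^2}$. Let $L^{-1}$ solve the Dirichlet problem on a disc, and let $\chi$ be a cut-off function in that disc. By Schauder estimates, the distribution $b_0(\zeta)=\int L(\chi L^{-1}\zeta)\ud b$ satisfies $b_0(\zeta)\lesssim h^2\|\zeta\|_{C^1}$. Where $\chi=1$ we have $L(b-b_0)=0$. So on a smaller disc $b-b_0=Qf$, with $Lf=0$ and $\|f\|_{C^7}\lesssim h$.

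The operator $L$ is the linearization of the equation at $u$. The contraction principle in $C^{5,1/2}$ therefore gives a solution $u'$ with the boundary values of $u+f$ and with $\|u'-u-f\|_{C^5}\lesssim h^2$.

Put $t'=x_3-u'(x)$ and $j=(1+|\nabla u|^2)^{1/2}$. We have $\mathrm d\mu=(j(y)+O(|t|+|\nu'|))\ud\tm$. With Lemma \ref{lem basic} this yields
\begin{equation}\label{eq weak}
\int\zeta(x)t'\ud\mu\lesssim h^2\|\zeta\|_{C^1},\qquad\int\zeta(x)\ud\mu-Q\int\zeta j\ud x\lesssim h\|\zeta\|_{C^1}.
\end{equation}

It remains to turn these weak estimates into a strong one. Let $\nu_u$ be the unit normal of the graph of $u$. For $Y=Y(x)$ consider the field $X=(Y,\nabla u\cdot Y)/\phi(\nu_u)$, which is orthogonal to $\nu_u$. In the original coordinates the integrand of $\delta_\phi V(X)$ equals $\dv Y+O(|Y|+\sqrt e\,|DY|)$. Test stationarity with $X$ and with $t'X$. We find that $\rho'=\mathbf p_\#\mu$ and $b'=\mathbf p_\#(t'\mu)$ satisfy the hypothesis of Lemma \ref{lem CZ}, with $\Delta\lesssim h+s$ and $\Delta\lesssim h^2+sh$ respectively.

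Take $s=h^{1/8}$ and use \eqref{eq weak} to evaluate $\rho'*k_s$ and $b'*k_s$. We obtain a Borel set $Z$ of area $\lesssim h^{1/16}$, carrying the singular part of $\rho'$, outside which
$$|\rho'_{ac}-Qj|\le h^{1/16},\qquad|b'_{ac}|\le h^{17/16}.$$
Outside $Z$ we thus have $|\bar u-u'|=|b'_{ac}|/\rho'_{ac}\le2h^{17/16}$. The second estimate in \eqref{eq weak}, with $\zeta$ a cut-off function, gives $\rho'(Z)\lesssim h^{1/16}$. By Jensen's inequality and $\int t'^4\ud\mu\lesssim h^4$, the contribution of $Z$ is $\lesssim h^{2+1/32}$.
\end{proof}

The last lemma of this section is a three-circle inequality. Its proof uses a Weiss-type form of the frequency computation of Almgren and of Garofalo and Lin, with polynomial weights as in the work of Kukavica.

\begin{lemma}\label{lem three}
Let $0<\iota\le1$ and suppose $D^2F(0)=I$. There are $\Gamma,\kappa_0,\gamma>0$, depending on $\phi,M,\iota$, with the following property. Suppose $\kappa\le\kappa_0$ and $|\nabla u(0)|\le\kappa d$, and put $\varrho(r)=\log r-\Gamma\kappa r^\iota$. Then, for $q\ge10$ and $d\le r_1\le r_2\le r_3\le1-d$,
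$$e^{-q\varrho(r_2)}H_u(r_2)\le Ce^{-q\varrho(r_3)}H_u(r_3)+Ce^{-q\varrho(r_1)}\bigl(H_u(r_1)+q\,d^{-C}h^{2+\gamma}\bigr).$$
\end{lemma}

\begin{proof}
Take $\theta$ from Theorem \ref{thm inner}, for a small fixed $\eta$. We write $\mathcal E$ for any quantity $\lesssim h^{2+\gamma}$. For $r\ge d$ we have $|A-I|+r|\nabla A|\le C\kappa r$ on $B_r$. Put
$$\varpi=(r^2-|y|^2)_+,\qquad g=1+\frac{Ay\cdot y-|y|^2}{r^2},\qquad Z=\frac{Ay}g .$$
On $B_r$ we have $Ay\cdot y=r^2g-\varpi$, and each of $g-1$, $r\partial_rg$, $DZ-I$ is $O(\kappa r)$. Integrating against $\tm$, define
\begin{gather*}
H=\int\varpi^3g\,t^2,\qquad B=-\int\varpi^3t\,Ay\cdot\nu',\qquad G=\int(1-\theta)\varpi^3\frac{(Ay\cdot\nu')^2}g,\\
\cD_0=\int(1-\theta)\varpi^4A\nu'\cdot\nu',\qquad\cD_1=\int\theta\,\varpi^4m\sigma,\qquad\cD=\cD_0+\cD_1 .
\end{gather*}
Since $|x-y|\le C|t|$, the quantities $H$ and $H_u$ are comparable up to an error $\mathcal E$. It suffices to treat $H$.

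From \eqref{V} with $\zeta=t\varpi^4$ and \eqref{eq negligible} we get $\cD=8B+\mathcal E$. From \eqref{H} with $Y=t^2\varpi^3Ay$ we get $\int t^2\dv(\varpi^3Ay)=-2B+\mathcal E$. Since $\dv(\varpi^3Ay)=(8+O(\kappa r))\varpi^3-6r^2\varpi^2g$, it follows that
\begin{equation}\label{eq Hprime}
rH'=(8+O(\kappa r))H+\tfrac14\cD+\mathcal E .
\end{equation}

For $X=m\varpi^4Z$ we have $|DX|\le Cr^2\varpi^3$ and
$$\Theta_y(\nu'):DX=\bigl((4+O(\kappa r))\varpi^4-4r^2\varpi^3\bigr)A\nu'\cdot\nu'+8\varpi^3(Ay\cdot\nu')^2/g .$$
The term containing $\eta$ in \eqref{eq inner} is at most $C\eta\,r\cD_1'$. For $\eta$ small we conclude that
\begin{equation}\label{eq Dprime}
r\bigl(\cD_0+\tfrac1{100}\cD_1\bigr)'\ge8\cD_0+16G-C\kappa r\cD+\mathcal E .
\end{equation}

Let $\tau(r)=qr\varrho'(r)-8$. For $\kappa_0$ small in terms of $\Gamma$ we have $q/10\le\tau\le q$ and $-r\tau'\ge\Gamma\iota^2\kappa r\tau$. By the Cauchy--Schwarz inequality and \eqref{eq negligible}, $16G\ge2\tau\cD-4\tau^2H+q\mathcal E$. Put
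$$E=\cD_0+\tfrac1{100}\cD_1-4\tau H,\qquad\text{so that}\qquad\cD=E+4\tau H+\tfrac{99}{100}\cD_1 .$$
Then \eqref{eq Hprime} and \eqref{eq Dprime} give
$$rE'\ge(8+\tau)E+\tfrac{99\tau-8}{100}\cD_1-4r\tau'H-C\kappa r(\cD+\tau H)+q\mathcal E .$$
Choose $\Gamma$ so large that $-4r\tau'H$ absorbs the terms of order $\kappa r\tau H$. Then
$$rE'\ge(qr\varrho'-C\kappa r)E+cq\cD_1+q\mathcal E,\qquad rH'=(qr\varrho'+O(\kappa r))H+\tfrac14E+\tfrac{99}{400}\cD_1+\mathcal E .$$

Multiply $E$ and $H$ by their integrating factors, both comparable to $e^{-q\varrho}$, and call the results $\hat E$ and $\hat H$. Put $\hat\cD=e^{-q\varrho}\cD_1\ge0$, and write $\hat{\mathcal E}$ for any quantity $\lesssim qe^{-q\varrho(r_1)}h^{2+\gamma}$. On $[r_1,r_3]$ we have
$$r\hat E'\ge cq\hat\cD+\hat{\mathcal E},\qquad r\hat H'=b_1\hat E+b_2\hat\cD+\hat{\mathcal E},\qquad\hat E\ge-Cq\hat H,$$
where $b_1,b_2\asymp1$.

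If $\hat E(r_2)\ge0$, then $\hat E\ge\hat{\mathcal E}$ on $[r_2,r_3]$, and so $\hat H(r_2)\le\hat H(r_3)+\hat{\mathcal E}$. If $\hat E(r_2)<0$, then $\hat E\le\hat{\mathcal E}$ on $[r_1,r_2]$, and
$$\int_{r_1}^{r_2}\hat\cD\,\frac{\mathrm dr}r\le-\frac Cq\hat E(r_1)+\hat{\mathcal E}\le C\hat H(r_1)+\hat{\mathcal E}.$$
In this case $\hat H(r_2)\le C\hat H(r_1)+\hat{\mathcal E}$.
\end{proof}

\section{Main results}\label{sec main}

\begin{miniremark}\label{normalization}
Let $V$ be a $\phi$-stationary integral $2$-varifold with a H\"older flat point. An affine change of variables turns $\phi$ into another smooth uniformly convex norm. So we may assume that the point is $0$, that its tangent plane is $\{x_3=0\}$, and that $D^2F(0)=I$. Restricting $V$ to a small cylinder, we may regard it as stationary in $\bC_{r_0}$, with
\begin{equation}\label{eq decay}
\mu(\bC_r)\le Mr^2,\qquad|x_3|\le Mr^{1+\alpha}\ \text{ on }\bC_r\cap\spt\mu\qquad(0<r\le r_0)
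\end{equation}
for some $M$ and $0<\alpha\le1$. We set
$$q_0=10+\alpha,\qquad\iota=\alpha/8,\qquad\|u\|_R=\max_{2\le i\le5}R^{i-1-\iota}\sup_{B_R}|D^iu| .$$
The last quantity is nondecreasing in $R$. By \eqref{eq decay}, $W(r)\le H_0(r)\le M^3r^{10+2\alpha}\le\frac12r^{q_0}$ for small $r$.
\end{miniremark}

\begin{lemma}\label{lem iteration}
In the setting of \ref{normalization}, suppose $0\in\Sing V$. There are $\beta,r_*,C>0$, depending only on $\phi,M,\alpha$, such that the following statements hold.
\begin{enumerate}
\item[(a)] Let $R_0\le\min\{r_0,r_*\}$ and $0<\omega_0\le R_0^{q_0}$. Let $u_0$ be a solution on $B_{R_0}$ with $|\nabla u_0|\le\frac12$, $\|u_0\|_{R_0}\le2$ and $H_{u_0}(R_0)\le\omega_0$. Then
$$W(r)\le C(r/R_0)^{10+\alpha/2}\omega_0+\omega_0^{1+\beta}\quad\text{for }r\le R_0/2 .$$
\item[(b)] There is $K<\infty$, depending on $V$, such that for every small $r$ there is a solution $u$ on $B_r$ with $\|u\|_r\le1$ for which $I=\int_{\bC_r}(x_3-u)^2\ud\mu$ satisfies
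$$0<I\le Cr^{4+2\alpha},\qquad I\le K\int_{\bC_{r/2}}(x_3-u)^2\ud\mu .$$
Moreover $\sup_{B_r}|\nabla u|\to0$ and $\int_{\bC_r}(\bar u-u)^2\ud\mu=o(I)$ as $r\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start from data as in (a). For (b) we take $u_0=0$ and $\omega_0=R_0^{q_0}$. We choose first $\beta$ small and then $r_*$ small, and put
$$\omega_{j+1}=\omega_j^{1+\beta},\qquad d_j=\omega_j^{5\beta},\qquad b=\alpha/(2q_0).$$

\emph{Construction of the solutions.} We define radii $R_j$ and solutions $u_j$ on $B_{R_j}$ with
$$H_{u_j}(R_j)\le\omega_j\le R_j^{q_0},\qquad|\nabla u_j|\le1,\qquad\|u_j\|_{R_j}\le\|u_0\|_{R_0}+1 .$$
Given $R_j$ and $u_j$, put $R_j'=(1-2d_j)R_j$ and $R_j''=(1-3d_j)R_j$. After rescaling the radius $(1-d_j)R_j$ to $1$, the hypotheses \ref{standing} hold with $d=d_j$ and
$$h^2=d_j^{-C}\omega_jR_j^{-10}\le d_j^{-C}\omega_j^{2b}.$$
Lemma \ref{lem centre} gives a solution $u_{j+1}$ on $B_{R'_j}$. In the original scale, an error $\lesssim h^{2+\gamma}$ in $H_u$ is at most $d_j^{-C}\omega_j^{1+b\gamma}\le\omega_{j+9}$, provided $\beta$ is small. Using also $\omega_j^{b/4}\le R_j^\iota$, we obtain
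\begin{equation}\label{eq step}
|\nabla(u_{j+1}-u_j)|\le\omega_j^{b/2},\qquad\|u_{j+1}-u_j\|_{R_j'}\le\omega_j^{b/4},\qquad R_j^6\int_{\bC_{R_j'}}(\bar u-u_{j+1})^2\ud\mu\le\omega_{j+9}.
\end{equation}
Let $R_{j+1}$ be the largest $r\le R_j''$ with $W(r)\le\omega_{j+1}/2$. The inductive conditions follow from \eqref{eq variance}, \eqref{eq step} and $W(r)\le\frac12r^{q_0}$. Since $W(sr)\le s^6W(r)$ for $s\le1$, we also have $R_{j+1}\ge\omega_j^\beta R_j$.

Suppose $R_j$ had a positive limit. Then the $u_j$ would converge near $0$ to a solution whose graph carries $\mu$. By \eqref{H} with $e=0$ the multiplicity would be constant, and $0$ would be regular. Hence $R_j\to0$.

At scale $R_j$ the function $u_j$ is almost affine, and $\mu$ is close both to its graph and to a positive multiple of the horizontal plane. So $\nabla u_j(0)\to0$, and \eqref{eq step} gives $|\nabla u_{j+1}(0)|\le2\omega_j^{b/2}$. We may therefore apply Lemma \ref{lem three} to $u_{j+1}$ at scale $R_j'$, with $\kappa=3(R_j')^\iota$. Put $\varrho(r)=\log r-3\Gamma r^\iota$. For $q\ge10$ and $R_{j+3}\le r_1\le r_2\le r_3\le R_j''$ we get
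\begin{equation}\label{eq three}
e^{-q\varrho(r_2)}W(r_2)\le Ce^{-q\varrho(r_3)}W(r_3)+Ce^{-q\varrho(r_1)}\bigl(W(r_1)+q\,\omega_{j+9}\bigr).
\end{equation}

\emph{The decay rate almost decreases.} Put $s_j=\varrho(R_j)-\varrho(R_{j+1})$ and $L_j=\log(\omega_j/\omega_{j+1})=(1+\beta)^jL_0$. Let $C_2$ be a large constant, and suppose that for some $j$ and $q$
\begin{equation}\label{eq slow}
10\le q\le\omega_j^{-\beta},\qquad qs_j\ge L_j+C_2 .
\end{equation}
Then $s_j\gg d_j$, so $R_{j+1}<R_j''$ and $W(R_{j+1})=\omega_{j+1}/2$. Use \eqref{eq three} with the radii $R_{j+2},R_{j+1},R_j''$. Since $qd_j\le1$, the first term on the right is absorbed into the left side. What remains gives $qs_{j+1}\ge L_{j+1}-C_2$. So \eqref{eq slow} holds for $j+1$ with $q(1+3C_2/L_{j+1})$ in place of $q$. The $L_i$ grow geometrically, and induction yields $\bar q\in[q,q(1+C/L_j)]$ such that
\begin{equation}\label{eq rate}
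\bar qs_i\ge L_i\quad\text{and}\quad W(R_{i+1})=\omega_{i+1}/2\qquad\text{for all }i\ge j .
\end{equation}
Summing over $i$, and using $\omega_i\le R_i^{q_0}$ and $R_i\to0$, we find that $\bar q\ge q_0$.

\emph{Proof of (a).} Take $q=10+\alpha/2$. Since $L_0$ is large, $q(1+C/L_0)<q_0$. So \eqref{eq slow} fails for $j=0$, which means that $\omega_1\le C(R_1/R_0)^q\omega_0$. For $r\ge R_1$ the claim now follows from \eqref{eq three} with the radii $R_1,r,R_0''$. For $r\le R_1$ we have $W(r)\le\omega_1$.

\emph{Proof of (b).} Since $\sum s_j=\infty$, we have $s_j\ge j^{-2}$ for infinitely many $j$. For such a $j$, if it is large, \eqref{eq slow} holds with $q=j^2(L_j+C_2)$. Hence \eqref{eq rate} holds for some finite $\bar q$ and all large $i$. In particular $s_i\to\infty$.

Given a small $r$, choose $j$ with $R_{j+2}\le2r\le R_{j+1}$, and let $u=u_{j+1}$. Then $r/2\ge R_{j+3}$ and $W(2r)\ge\omega_{j+2}/2$. Use \eqref{eq three} with $q=3\bar q$ and the radii $r/2,2r,R_j''$. Both $e^{-3L_j}\omega_j$ and $\omega_{j+9}$ are $o(\omega_{j+2})$, so the corresponding terms are absorbed. We obtain $2W(2r)\le KW(r/2)$ with $K$ independent of $r$. Thus
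$$r^6I\le H_u(2r)\le2W(2r)\le KW(r/2)\le Kr^6\int_{\bC_{r/2}}(x_3-u)^2\ud\mu\le Kr^6I .$$
Together with \eqref{eq step}, this proves all the claims.
\end{proof}

We can now prove Theorem \ref{thm branch}. The final step uses the Hopf differential; compare \cite{HS22}, where two-dimensional stationary multivalued maps are studied.

\begin{proof}[Proof of Theorem \ref{thm branch}]
Let $\Sigma_j$ be the set of singular H\"older flat points $z$, with tangent plane $\Pi_z$, such that $\bB_{1/j}(z)\subseteq U$ and, for all $r\le1/j$,
$$\mu(\bB_r(z))\le jr^2,\qquad\dist(\,\cdot-z,\Pi_z)\le jr^{1+1/j}\ \text{ on }\bB_r(z)\cap\spt\mu .$$
These sets cover all singular H\"older flat points. Suppose that $\HM^s(\Sigma_j)>0$ for some $j$ and some $s>0$. By the density theorem for Hausdorff content \cite[2.10.19(2)]{Fed}, there are a point of $\Sigma_j$, which we normalize as in \ref{normalization}, and radii $r_i\to0$ with $\HM^s_\infty(\Sigma_j\cap\bB_{r_i/4})\ge cr_i^s$. Along a subsequence, the closures of $r_i^{-1}(\Sigma_j\cap\bB_{r_i/4})$ converge to a compact set $Z\times\{0\}$, where $Z\subseteq\overline B_{1/4}$ and $\HM^s_\infty(Z)>0$. We reach a contradiction by showing that $Z$ is finite.

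\emph{The blow-up.} Let $u_i$ and $I_i$ be given by Lemma \ref{lem iteration}(b) at radius $r_i$. After rescaling, \ref{standing} holds with $d=\frac1{100}$, $h_i^2=I_ir_i^{-4}\to0$ and $\kappa_i\to0$, and $A$ converges to the identity. Apply Theorem \ref{thm inner} with $\eta_i\to0$ so slowly that its errors are $o(h_i^2)$. Along a subsequence, the measures
$$h_i^{-2}\pi_\#(t^2\tm_i),\qquad-h_i^{-2}\pi_\#\bigl((1-\theta_i)t\nu'\tm_i\bigr),\qquad h_i^{-2}\pi_\#\bigl((1-\theta_i)\nu'\otimes\nu'\tm_i\bigr)$$
converge in $B_{3/4}$ to measures $v$, $\mathfrak c$, $\fd$. By Lemma \ref{lem iteration}(b), $v\ne0$. Pass to the limit in \eqref{H} with fields $t^2Y(y)$, in \eqref{V} with functions $t\zeta(y)$, and in \eqref{eq inner}. Using \eqref{eq negligible}, we obtain
\begin{equation}\label{eq limit}
\nabla v=2\mathfrak c,\qquad\dv\mathfrak c\ge\tr\fd,\qquad\dv\bigl(\fd-\tfrac12(\tr\fd)I\bigr)=0,\qquad\begin{pmatrix}v&\mathfrak c^{\mathsf T}\\\mathfrak c&\fd\end{pmatrix}\ge0 .
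\end{equation}

\emph{Decay at points of $Z$.} Let $y\in Z$, and take $z_i\in\Sigma_j$ with $z_i/r_i\to(y,0)$. The rescaled supports converge to the whole horizontal plane, so $\Pi_{z_i}$ converges to that plane. We can therefore normalize at $z_i$ by affine maps that preserve vertical lines and whose linear parts tend to the identity. By the definition of $\Sigma_j$, the bounds \eqref{eq decay} then hold at $z_i$ with uniform constants.

Apply Lemma \ref{lem iteration}(a) at $z_i$, with $R_0=r_i/4$, $\omega_0=r_i^6I_i$, and the transform of $u_i$ as $u_0$. Recall that $\bar u$ minimizes the mean square height on each vertical line. For each fixed small $\delta>0$ we get
$$\int_{B_{\delta r_i}(\mathbf pz_i)\times\R}(x_3-\bar u)^2\ud\mu\le C\delta^{4+\alpha/2}I_i+o(I_i).$$
By Lemma \ref{lem iteration}(b) we may replace $\bar u$ by $u_i$. Hence
\begin{equation}\label{eq zero}
v(B_\delta(y))\le C\delta^{4+\alpha/2}\qquad\text{for }y\in Z .
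\end{equation}

\emph{Conclusion.} The third relation in \eqref{eq limit} says that $\Phi=\fd_{11}-\fd_{22}-2\mathrm i\,\fd_{12}$ is a holomorphic function. We have $2|\Phi|\le2\tr\fd\le\Delta v$, so \eqref{eq zero} implies that $\Phi=0$ on $Z$. If $\Phi\not\equiv0$, then $Z$ is finite.

If $\Phi\equiv0$, then $\fd=\lambda I$ for a nonnegative measure $\lambda$. By \eqref{eq limit}, the mollifications satisfy
$$|\nabla v_\delta|^2=4|\mathfrak c_\delta|^2\le4v_\delta\lambda_\delta\le v_\delta\Delta v_\delta .$$
So $\log(v_\delta+\delta)$ is subharmonic. Since $v$ is subharmonic, $v_\delta$ decreases to $v$ as $\delta\downarrow0$. Therefore $\log v$ is subharmonic, and it is not identically $-\infty$. By \eqref{eq zero} and the mean value inequality, $v(x)\le C|x-y|^2$ near each $y\in Z$. The locally finite measure $\Delta\log v$ thus has an atom of mass at least $4\pi$ at each point of $Z$. Again $Z$ is finite.
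\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
The singular points that are not H\"older flat form a set of dimension at most $2-\eps_0$, by Theorem \ref{thm flat}. The remaining ones form a set of dimension zero, by Theorem \ref{thm branch}.
\end{proof}

\begin{remark}
The proof of Lemma \ref{lem iteration}(b) shows that $W$ is positive and doubling at a singular H\"older flat point. This gives strong unique continuation. If $0$ is a H\"older flat point, normalized as in \ref{normalization}, and some Borel function $f$ satisfies $\int_{\bC_r}(x_3-f(x))^2\ud\mu=O(r^N)$ for every $N$, then $0$ is regular.
\end{remark}

\begin{remark}
In Theorems \ref{thm main} and \ref{thm branch}, stationarity cannot be weakened to bounded mean curvature. Already for the Euclidean norm, Brakke's example \cite[6.1]{Bra} has a singular set of positive measure.
\end{remark}

\begin{remark}\label{rmk dimension}
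The essential use of $n=2$ is in Theorem \ref{thm inner}. In dimension $n$ the energy bound allows about $h^{2-n}$ necks of size $h$, and their total radius is small only for $n=2$. For $n\ge3$ the necks may form long filaments, and we have no control of the anisotropic stress carried along them.
\end{remark}

\end{document}
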